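# Proof of fading ergodicity in the ultrametric model and of its exponent in the quantum sun model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenstate thermalization hypothesis (ETH) ties the variance of matrix elements to the level spacing $\Delta$. The fading ergodicity conjecture states that near an ergodicity breaking transition this variance becomes $\Delta/\Gamma$, with $\Gamma$ the Thouless energy. Here we establish this law in two models, for all couplings $1/\sqrt2<\alpha<1$. In the quantum sun model we determine the mean square matrix element in the Thouless window up to polynomial factors, with no assumption on the level statistics. In the ultrametric model we obtain the exact variance, the Lorentzian line shape, the Gaussian distribution and the absence of outliers. We also prove that its level statistics are of Wigner–Dyson type down to the critical point. The results extend to inner spins and give a continuous family of fluctuation exponents.

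## I. Introduction

Random-matrix theory describes two aspects of a thermalizing quantum system. One is the statistics of neighboring levels. The other is the statistics of the matrix elements $O_{nm}=\langle n|\hat O|m\rangle$ in the energy eigenbasis, for which the conventional ETH [1] postulates

$$O_{nm}=O_{\rm mc}(\bar E)\,\delta_{nm}+\Delta^{1/2}f(\bar E,\omega)R_{nm}. \tag{1}$$

Here $\bar E$ and $\omega$ are the mean and the difference of $E_n$ and $E_m$, the $R_{nm}$ are of order one, and $f$ depends at most polynomially on the number $L$ of spins.

Kliczkowski, Świętek, Hopjan and Vidmar [2] proposed that the two aspects separate before ergodicity is lost. In their fading ergodicity regime the levels still follow the Gaussian orthogonal ensemble (GOE), while for $\omega\lesssim\Gamma$

$$\overline{|O_{nm}|^2}\propto\Delta/\Gamma\propto2^{-2L/\eta},\qquad\eta>2. \tag{2}$$

For the outermost spin of the quantum sun model [3] they predicted $\eta=2/(1-\zeta)$, where $\zeta=\ln\alpha/\ln\alpha_c$ and $\alpha_c=1/\sqrt2$. Their derivation assumes a line shape and a golden-rule value of $\Gamma$, and it is supported by exact diagonalization. The same behavior was later found numerically [4] in the Rosenzweig–Porter model and in the ultrametric model [5], the random-matrix counterpart of the quantum sun.

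Less is known rigorously. The quantum sun model is localized at small $\alpha$ [6]. For the ultrametric model, von Soosten and Warzel proved localization for $\alpha<\alpha_c$ [7]. They proved delocalization and GOE statistics for $\alpha>2^{-1/4}$, assuming a positive density of states, and left $\alpha_c<\alpha\le2^{-1/4}$ open [8]. Power-law band matrices are treated in [9]. For Rosenzweig–Porter models there are results on eigenvector components [10] and upper bounds of ETH type [11]. Upper bounds also follow from permutation invariance [12]. Gaussian fluctuations of $O_{nn}$ are known for deformed Wigner matrices at coupling of order one [13]. To our knowledge, Eq. (2) has not been proved for either the quantum sun or the ultrametric model.

Here we prove it for the quantum sun model as a statement about the mean square. For the ultrametric model we prove a sharper form, together with the GOE statistics that the scenario requires.

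## II. Statements of the ETH breakdown

Throughout, $\alpha_c<\alpha<1$, so that $0<\zeta<1$ and $\alpha^{2L}=2^{-\zeta L}$. Both models have a dot with a fixed number $N$ of spins and $L$ outer spins, and $\mathcal D=2^{N+L}$. The observable is $\hat O=2\hat S^z_j$. We write $\langle\cdot\rangle$ for the normalized trace. Constants $c,C>0$ do not depend on $L$ or $j$.

The quantum sun Hamiltonian is

$$H=H_{\rm dot}+\sum_{i=1}^L\alpha^{u_i}\hat S^x_{n(i)}\hat S^x_i+\sum_{i=1}^Lh_i\hat S^z_i .$$

As in [2], $H_{\rm dot}$ is a GOE matrix, $n(i)$ is a spin of the dot, $|u_i-(i-1)|\le0.2$, and the $h_i$ are independent and uniform on $[1/2,3/2]$.

Put $\gamma_j=\pi\alpha^{2j-2.4}$ and $\tilde O_{nm}=O_{nm}-O_{\rm mc}(E_n)\delta_{nm}$. Here $O_{\rm mc}$ is any function bounded by $1$ with Lipschitz constant at most $1/6$, possibly depending on the realization. For large $L$ this admits every smooth function of $E/L$.

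**Theorem 1.** *In the quantum sun model, for all $1\le j\le L$,*

$$\frac cL\le2^L\alpha^{2j}\,\frac{\mathbb E\sum_{|E_n-E_m|<\gamma_j}\tilde O_{nm}^2}{\mathbb E\,\#\{(n,m):|E_n-E_m|<\gamma_j\}}\le C\sqrt L .$$

For $j/L\to x$ the fluctuation exponent of this average is therefore

$$\eta(x)=\frac{2}{1-x\zeta}. \tag{3}$$

The prediction of [2] is the case $x=1$. The conventional value $\eta=2$ fails for every $x>0$.

To define the ultrametric model, let $W_d(t)$ be a $d\times d$ GOE matrix with entry variances $(1+\delta_{ab})t/d$. Let $D_r=2^{N+r}$ and $t_r\asymp\alpha^{2r}$. Set $H_0=W_{D_0}(t_0)$ and

$$H_r=(H_{r-1}\oplus H'_{r-1})+W_{D_r}(t_r),$$

where $H'_{r-1}$ is an independent copy. Spin $r$ labels the two summands, and $H=H_L$.

We show that the mean density of states converges to a bounded probability density $\varrho$. Fix $E_0$ outside an exceptional set of $\varrho$-measure zero, and write $\varrho=\varrho(E_0)>0$. Fix $x\in(0,1]$, let $xL\le j\le L$, and define

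$$\Delta=\frac1{\mathcal D\varrho},\qquad\Gamma=2\pi\varrho\sum_{r=j}^Lt_r,\qquad\sigma^2(\omega)=\frac\Delta\pi\,\frac{\Gamma}{\Gamma^2+\omega^2}. \tag{4}$$

Put $\sigma=\sigma(0)$ and $\mathcal W=[E_0-2\alpha^j,E_0+2\alpha^j]$. Below, $\kappa>0$ is arbitrarily small, and constants may depend on $\kappa$, $x$ and $E_0$. "With overwhelming probability" (w.o.p.) means that the failure probability is smaller than any inverse power of the dimension.

**Theorem 2.** *In the ultrametric model, the local correlation functions at $E_0$ converge to those of the GOE. W.o.p. every eigenstate with energy in $\mathcal W$ obeys $\max_a|\psi(a)|^2\le\mathcal D^{-1+\kappa}$.*

**Theorem 3.** *In the ultrametric model the following hold.*

*(a) W.o.p., $|O_{nm}|\le\mathcal D^\kappa\sigma$ for all $E_n,E_m\in\mathcal W$.*

*(b) Let $I$ and $I+\omega$ be intervals in $\mathcal W$ of width $w\in[\mathcal D^{-1+\kappa},\mathcal D^{-\kappa}\Gamma]$. W.o.p. the average of $O_{nm}^2$ over $E_n\in I$, $E_m\in I+\omega$ equals $\sigma^2(\omega)+O(\mathcal D^{-c}\sigma^2)$.*

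*(c) Draw $E$ uniformly from $[E_0-\alpha^j,E_0+\alpha^j]$, let $n$ label the first level above $E$, and give the eigenvectors random signs. For fixed $p$, the entries $O_{n+a,n+b}/\sigma$ with $0\le a\le b<p$ converge in law to independent centered Gaussians of variance $1+\delta_{ab}$.*

*(d) Let also $\mathcal D^{-1+\kappa}\le\omega\le C\Gamma$, and let $n'$ label the first level above $E+\omega$. Then the entries $O_{n+a,n'+b}/\sigma(\omega)$ with $0\le a,b<p$ converge in law to independent standard Gaussians.*

Thus Eq. (2) holds with the constant $1/\pi$ off the diagonal and $2/\pi$ on it, and the exponent is again given by Eq. (3). Together with [7], Theorem 2 places the transition exactly at $\alpha_c$.

## III. Softening of ETH in the quantum sun model

The proof of Theorem 1 shows that a finite spectral weight lies below $\gamma_j$, and that few pairs of levels are available to carry it.

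### A. The golden rule as an inequality

Fix all disorder except $h=h_j$. In the basis of spin $j$,

$$H=\begin{pmatrix}H'+h/2&V\\V&H'-h/2\end{pmatrix},\qquad v:=\|V\|=\alpha^{u_j}/4 .$$

For a unit vector $\chi$ of the other spins, let $a(\tau)$ and $b(\tau)$ be the components of $e^{-i(H-h/2)\tau}|\chi\uparrow\rangle$. Put $\varphi(h)=1-\langle\chi|e^{iH'\tau}|a(\tau)\rangle$. We claim that

$$\int_{\mathbb R}\mathrm{Re}\,\varphi(h)\,dh\le\pi v^2\tau\le\gamma_j\tau/16. \tag{5}$$

This is a relative of the Zakharov–Shabat trace formula [14]. For $\mathrm{Im}\,h\ge0$ the evolution is a contraction, so $\mathrm{Re}\,\varphi$ is bounded, harmonic and nonnegative there. At $h=iy$,

$$\dot a=-iH'a-iVb,\qquad\dot b=-(y+iH')b-iVa .$$

Hence $\|b\|\le v/y$ and $|\varphi(iy)|\le v^2\tau/y$. Multiplying the Poisson formula for $\mathrm{Re}\,\varphi(iy)$ by $y$ and letting $y\to\infty$ gives Eq. (5).

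We draw two consequences. First, the flip probability obeys $1-\|a\|^2\le2\,\mathrm{Re}\,\varphi$. The density of $h$ is at most one, so averaging over a basis of $\chi$ gives

$$\mathbb E\,\mathcal D^{-1}\sum_{n,m}O_{nm}^2\,[1-\cos(E_n-E_m)\tau]\le\gamma_j\tau/4 .$$

The average of $1-\cos\omega\tau$ over $\tau\in[0,2/\delta]$ is at least $1/2$ when $|\omega|\ge\delta$. Taking $\delta=\gamma_j$, we find

$$\mathbb E\,\mathcal D^{-1}\sum_{|E_n-E_m|<\gamma_j}O_{nm}^2\ge1/2. \tag{6}$$

Second, let $\chi$ be an eigenvector of $H'$. Draw a level $n$ with probability $|\langle n|\chi\uparrow\rangle|^2$, and call $X=E_n-E_\chi-h/2$ its displacement. Then $\mathrm{Re}\,\varphi$ is the mean of $1-\cos X\tau$. The same time average gives, for each $\chi$ and with $h$ random,

$$\Pr(|X|\ge\delta)\le\gamma_j/(8\delta). \tag{7}$$

The down spin is symmetric.

### B. Absence of level clustering

Let $\Pi_L(\Omega)$ be the probability that two independently and uniformly chosen levels of $H$ are closer than $\Omega$.

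**Lemma.** $\Pi_L(\Omega)\le C(\Omega+L\alpha^{2L})$.

*Proof.* The kernel $\Lambda_\Omega(\omega)=(1-|\omega|/\Omega)_+$ is positive definite. Hence $\|\mu\|^2=\mathbb E\iint\Lambda_\Omega(E-E')\,d\mu\,d\mu$ defines a seminorm on random measures. Let $p_L(\Omega)=\|\mu_L\|^2$, where $\mu_L$ is the normalized counting measure of the levels. Then $p_L$ is increasing, and $\Pi_L(\Omega)\le2p_L(2\Omega)$.

For constants $K,R\ge1$ chosen below, we show by induction that

$$p_L(\Omega)\le R\Omega\quad\text{for}\quad\Omega\ge\Omega_L:=K(L+1)\alpha^{2L}.$$

This is trivial for $\Omega\ge1$, and hence for $L=0$. Since $\Omega_{L-1}\le\alpha^{-2}\Omega_L$, the hypothesis gives $p_{L-1}(\Omega)\le\alpha^{-2}R\Omega$ for all $\Omega\ge\Omega_L$.

By completeness, $\mu_L$ is obtained by choosing an eigenstate of the system with $L-1$ spins, choosing a direction of spin $L$, and adding the displacement $X$. Fix $\theta\le1/2$ and split $\mu_L=\mu_{\rm near}+\mu_{\rm far}$ according to whether $|X|<\theta\Omega$. For two independent samples, let $\omega$ be the difference of the two levels of the smaller system. It is independent of $h_L$.

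In the near part, the displacements raise the kernel to at most $(1+2\theta)\Lambda_{(1+2\theta)\Omega}$. Its argument is $\omega$ for equal spin directions and $\omega\pm h_L$ for opposite ones. Averaging the second case over $h_L$, we get

$$\|\mu_{\rm near}\|^2\le\tfrac12(1+2\theta)^2(\alpha^{-2}R+1)\,\Omega .$$

In the far part, the triangle inequality reduces the estimate to two samples with equal spin directions. They contribute only if $|X|,|X'|\ge\theta\Omega$ and $|\omega+X-X'|<\Omega$. This forces $\max(|X|,|X'|)\ge\frac\theta2\max(\Omega,|\omega|)$. By Eq. (7),

$$\|\mu_{\rm far}\|^2\le\frac{\gamma_L}{2\theta}\int_\Omega^\infty\frac{\Pi_{L-1}(\delta)}{\delta^2}\,d\delta\le\frac{\gamma_L}{2\theta}\,(1+4\alpha^{-2}RL)\le\frac{CR\,\Omega}{\theta K},$$

where we used $\ln(1/\Omega)\le L$. Altogether,

$$\sqrt{\frac{p_L(\Omega)}{R\Omega}}\le(1+2\theta)\sqrt{\frac1{2\alpha^2}+\frac1{2R}}+\sqrt{\frac C{\theta K}} .$$

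Since $2\alpha^2>1$, the right side is at most one for small $\theta$ and large $R$ and $K$. ∎

### C. Fluctuations of matrix elements

The denominator in Theorem 1 is $\mathcal D^2\,\Pi_L(\gamma_j)$, and the lemma gives $\Pi_L(\gamma_j)\le CL\alpha^{2j}$. Since $\mathbb E\langle H^2\rangle\le CL$, on average half of the levels lie in an interval of length $C\sqrt L$. Cutting it into bins of width $\gamma_j$ and applying the Cauchy–Schwarz inequality gives $\Pi_L(\gamma_j)\ge c\alpha^{2j}/\sqrt L$.

The numerator is at most $4\mathcal D$. Subtracting $O_{\rm mc}$ lowers the weight in Eq. (6) by at most $2|\langle\hat O\,O_{\rm mc}(H)\rangle|$. Flipping spin $j$ shows that

$$2\langle\hat O\,O_{\rm mc}(H)\rangle=\big\langle\hat O\,[O_{\rm mc}(H)-O_{\rm mc}(H-h_j\hat O)]\big\rangle .$$

Lipschitz functions of Hermitian matrices keep their Lipschitz constant in the Hilbert–Schmidt norm. The modulus is therefore at most $h_j/6\le1/4$, and the numerator is at least $\mathcal D/4$. This proves Theorem 1. ∎

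## IV. Exact fluctuations: Ultrametric model

Let $G=(H-z)^{-1}$, $z=E+iy$ and $m=\langle G\rangle$. We regard $W_d(\tau)$ as a Brownian motion. We write $m_{r,\tau}$ for the function $m$ of $(H_{r-1}\oplus H'_{r-1})+W_{D_r}(\tau)$, with $0\le\tau\le t_r$, and $m_r=m_{r,t_r}$.

### A. Spectral statistics

Let $\mathfrak m(E)$ be the boundary value of the Stieltjes transform of $\varrho$. We abbreviate $\mathfrak m=\mathfrak m(E_0)$, so that $\mathrm{Im}\,\mathfrak m=\pi\varrho$. Appendix A proves that $\varrho$ exists and gives the following local law.

**Proposition 1.** *For $\varrho$-almost every $E_0$, all large $r_0$ and all $r\ge2r_0$, w.o.p.*

$$|m_{r,\tau}(z)-\mathfrak m|\le D_{r_0}^{-c}+CD_r^{-\kappa/2}$$

*for all $\tau$ and all $|z-E_0|\le D_{r_0}^{-\zeta}$ such that either $y\ge t_rD_r^{-c}$, or $y\ge D_r^{-1+\kappa}$ and $\tau\ge t_r/2$.*

We combine this with Theorem 2.2 of Landon, Sosoe and Yau [15]. Let $A$ be deterministic with $\|A\|\le\mathcal D^C$ and $c\le\mathrm{Im}\,m_A\le C$ for $|E-E_0|\le\ell$, $g\le y\le10$. Suppose that for some $\epsilon>0$

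$$g\ge\mathcal D^{-1+\epsilon},\qquad\ell\le\mathcal D^{-\epsilon},\qquad g\mathcal D^\epsilon\le t\le\ell^2\mathcal D^{-\epsilon}.$$

Then the correlation functions of $A+W_{\mathcal D}(t)$ at $E_0$, unfolded with the free-convolution density, converge to those of the GOE.

Take $A=H_{L-1}\oplus H'_{L-1}$, $t=t_L$, $g=t_L\mathcal D^{-c}$ and $\ell=t_L^{1/4}$. Proposition 1 with a fixed $r_0$ gives the hypothesis w.o.p. for small $y$. It extends to $y\le10$ because $y\,\mathrm{Im}\,m$ is increasing and at most one.

The free-convolution density is $\mathrm{Im}\,\mu/\pi$, where $\mu=m_A(E_0+t_L\mu)$. Taking $r_0=\lfloor L/2\rfloor$, the right side maps a fixed disc around $\mathfrak m$ into a disc of radius $o(1)$ around $\mathfrak m$. Hence $\mu\to\mathfrak m$, which proves the first claim of Theorem 2.

### B. Variance of matrix elements

Let $y=\mathcal D^{-1+\kappa}$ with $\kappa<1-\zeta$, and let $E$ and $E'=E+\omega$ lie within $4\alpha^j$ of $E_0$. Put $P_1=\mathrm{Im}\,G(E+iy)$, $P_2=\mathrm{Im}\,G(E'+iy)$ and

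$$q=\langle G\hat O\rangle,\qquad F=\langle P_1\hat OP_2\hat O\rangle,\qquad\Phi=\langle[(P_1+P_2)\hat O]^4\rangle .$$

**Proposition 2.** *W.o.p., uniformly in $E$, $E'$ and $a$,*

$$\Big|F-\frac{\pi\varrho\,\Gamma}{\Gamma^2+\omega^2}\Big|\le\frac{\mathcal D^{-c}}\Gamma,\qquad|q|\le\mathcal D^{-c}\sigma,\qquad\mathrm{Im}\,G_{aa}\le\mathcal D^\kappa .$$

*Moreover, $\mathbb E\,\Phi\le C/(y\Gamma^2)$.*

The proof is in Appendix B. At $E=E_n$ and $E'=E_m$ we have $|\psi_n(a)|^2\le y\,\mathrm{Im}\,G_{aa}$ and $O_{nm}^2\le\mathcal Dy^2F$. This completes Theorem 2 and proves Theorem 3(a), even within $4\alpha^j$ of $E_0$.

For part (b), take $y=\mathcal D^{-1+\kappa/2}$ and integrate $\mathrm{Im}\,m$, $\mathrm{Im}\,q$ and $F$ over the windows. This yields the sums of $1$, $O_{nn}$ and $O_{nm}^2$ with each indicator function replaced by its Poisson smoothing. At distance $s$ from the endpoints of a window, the two differ by at most $C\min(1,y/s,yw/s^2)$.

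Within $4\alpha^j$ of $E_0$, an interval of length $y$ holds at most $C\mathcal Dy$ levels. By part (a), these levels cause a relative error at most $\mathcal D^{\kappa'}y/w$ for any $\kappa'>0$, measured against $\mathcal Dw$, $\mathcal Dw\sigma$ and $(\mathcal Dw\sigma)^2$, respectively. More distant levels contribute at most $C\mathcal Dwy/\alpha^j$ to each sum, by Proposition 1 at height $\alpha^j$ and $\sum_mO_{nm}^2=1$. This is negligible because $\sigma\asymp\mathcal D^{-1/2}\alpha^{-j}$. Therefore, w.o.p., $I$ contains $k=(1+O(\mathcal D^{-c}))w/\Delta$ levels, part (b) holds, and

$$\Big|\sum_{E_n\in I}O_{nn}\Big|\le\mathcal D^{-c}k\sigma. \tag{8}$$

Next take $w=y=\mathcal D^{-1+\kappa}$. On both windows $P_1+P_2\ge c/w$. The compression $O_I$ of $\hat O$ to the states in the two windows thus obeys

$$\mathbb E\,\mathrm{Tr}\,O_I^4\le Cw^4\mathcal D\,\mathbb E\Phi\le C(\mathcal Dw)^3\sigma^4. \tag{9}$$

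### C. Distribution of matrix elements

Foini and Kurchan [16] postulated that eigenvectors of nearby levels are statistically invariant under rotations among themselves. We now prove this for $H$.

Condition on $A=H_{L-1}\oplus H'_{L-1}$ and on the spectrum of $H$. With respect to Haar measure, the eigenvector matrix has density

$$\mathsf p\propto\exp\Big(\frac{\mathcal D}{2t_L}\sum_nE_nA_{nn}\Big),\qquad A_{nm}=\langle n|A|m\rangle .$$

Let $\partial$ generate rotations of the pair $|n\rangle,|m\rangle$, and let $\bar A_n$ be the conditional mean of $A_{nn}$. Then $\partial A_{nn}=-\partial A_{mm}=2A_{nm}$ and $\partial A_{nm}=A_{mm}-A_{nn}$. Integration by parts gives the Fisher information

$$\mathcal I_{nm}=\int(\partial\ln\mathsf p)^2\,\mathsf p=-\int(\partial^2\ln\mathsf p)\,\mathsf p=\frac{\mathcal D}{t_L}(E_n-E_m)(\bar A_n-\bar A_m).$$

Since $\mathcal I_{nm}\ge0$, the sequence $\bar A_n$ is increasing. Also, $|\bar A_n-E_n|$ is at most the conditional mean of $\|H-A\|$, and $\mathbb E\|H-A\|\le C\alpha^j$.

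Let $I=[E,E+w)$ with $w=\mathcal D^{-1+\kappa}$ and $E$ random as in part (c). A given increment $\bar A_{n+1}-\bar A_n$ falls inside $I$ with probability at most $w/(2\alpha^j)$. The relevant increments sum to at most $C\alpha^j$ on average. Hence the mean oscillation of $\bar A$ over $I$ is at most $Cw$, and

$$\mathbb E\max_{E_n,E_m\in I}\mathcal I_{nm}\le C\mathcal Dw^2/t_L .$$

A rotation of the $k\le C\mathcal D^\kappa$ states in $I$ is a product of at most $k^2$ plane rotations. Each changes $\mathsf p$ in $L^1$ by at most $\pi\sqrt{\mathcal I_{nm}}$, and sign changes are exact symmetries. An independent Haar rotation of these states therefore changes the joint law, in total variation, by at most $C\mathcal D^{3\kappa}(\mathcal Dt_L)^{-1/2}+o(1)$. This vanishes for $\kappa<(1-\zeta)/6$. The same holds for $I+\omega$.

We may thus replace the block $Y=(O_{nm}/\sigma)_{E_n,E_m\in I}$ by $R^TYR$, with $R$ Haar distributed. By Eq. (8), part (b) and Eq. (9), in probability

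$$\mathrm{Tr}\,Y/k\to0,\qquad\mathrm{Tr}\,Y^2/k^2\to1,\qquad\|Y\|/k\to0 .$$

The first $p$ columns of $R$ can be written as $Z(Z^TZ)^{-1/2}$, where $Z$ is a $k\times p$ standard Gaussian matrix and $Z^TZ/k\to1$. In the eigenbasis of $Y$, the matrix $Z^TYZ/k$ is a sum of $k$ independent terms. The three limits say that its mean vanishes, that its entries have variance $1+\delta_{ab}$, and that Lyapunov's condition holds. The entries are uncorrelated, so part (c) follows.

For part (d) the two windows are disjoint and rotate independently. The same argument applies with singular values in place of eigenvalues. ∎

## V. Conclusions

Fading ergodicity holds in the ultrametric model throughout $\alpha_c<\alpha<1$. The levels are GOE-like and the eigenstates are fully extended. The matrix elements are Gaussian with the variance of Eq. (4), which exceeds the conventional ETH value by an exponentially large factor. In the quantum sun model, the conjectured exponent is exact for the mean square in the Thouless window. Both models give the family of exponents in Eq. (3).

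The results have limits. Theorem 1 does not show that the weight is spread evenly over the window, and it does not separate diagonal from off-diagonal elements. Thermalization and GOE statistics in the quantum sun model therefore remain open. Theorems 2 and 3 hold at almost every energy rather than at a prescribed one, and the Gaussian law involves an average over a shrinking energy window.

## Appendix A: Local density of states

For a $d\times d$ block, $dW\,B\,dW=(\langle B\rangle+B^T/d)\,d\tau$. With primes denoting $z$-derivatives, Itô's formula gives

$$dG=-G\,dW\,G+\Big(mG'+\frac{G''}{2d}\Big)d\tau. \tag{A1}$$

The martingale $\mathrm{Tr}(B\,dW)$ has quadratic variation at rate at most $(2/d)\,\mathrm{Tr}\,BB^\dagger$.

The diagonal entries of $H_r$ are independent, identically distributed Gaussians with variance bounded below. By spectral averaging, the mean of $\mathrm{Im}\,G_{aa}$ over $H_{aa}$ is at most $C$, so the mean density of states is bounded. Resampling $H_{aa}$ changes $m_r$ by at most $\pi/(D_ry)$. Thus $\mathbb E(\mathrm{Im}\,m_r)^2\le C\,\mathbb E\,\mathrm{Im}\,m_r$ for $y\ge1/(2D_r)$, and at these heights

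$$\mathbb E\int|m_r(E+iy)|^2dE\le C. \tag{A2}$$

### 1. A contraction

Let $\|u\|_a^2=\int_{y>a}|u|^2\,dE\,dy$. This is a logarithmic energy, which we use in the spirit of the modulated energy method [17].

Consider two flows, driven by the same or by independent noise. Put $u=m-\tilde m$ and $b=(m+\tilde m)/2$. By Eq. (A1), the drift of $u$ is $(bu)'+u''/2d$. We bound its two parts and the Itô term in turn.

The expression $2\,\mathrm{Re}[\bar u(bu)']$ is the divergence of the planar field $|u|^2(\mathrm{Re}\,b,\mathrm{Im}\,b)$. It integrates to $-\int_{y=a}|u|^2\,\mathrm{Im}\,b\,dE\le0$. The term $u''/2d$ contributes $-\|u'\|_a^2/d\le0$. The Itô term is at most $C(da)^{-2}$, because $m$ has quadratic variation at rate at most $2d^{-3}\mathrm{Tr}|G|^4$. Therefore

$$\mathbb E\|u_t\|_a^2\le\mathbb E\|u_0\|_a^2+Ct/(da)^2. \tag{A3}$$

Choose $a_r=D_r^{-(2+\zeta)/3}$, so that $t_r/(D_ra_r)^2\asymp a_r$. Let $V_r=\mathbb E\|m_r-\mathbb Em_r\|_{a_r}^2$. Taking a direct sum halves the variance. Changing the cutoff from $a_r$ to $a_{r-1}$ costs $Ca_r$, by Eq. (A2). Equation (A3) for independent copies then gives $V_r\le V_{r-1}/2+Ca_r$. Since $a_{r-1}/a_r$ is a constant smaller than $2$,

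$$V_r\le Ca_r. \tag{A4}$$

### 2. Regularity of the mean

Let $\phi_r(\xi)=\mathbb E\langle e^{-iH_r\xi}\rangle$, so that $\mathbb Em_r=i\int_0^\infty e^{iz\xi}\phi_r\,d\xi$. The bounded density gives $\int|\phi_r|^2\le C$. The variable $\langle H_r\rangle$ is Gaussian and independent of the traceless part of $H_r$, so $|\phi_r|\le e^{-c\xi^2/D_r}$. Hence $\int_0^\infty\xi|\phi_r|^2d\xi\le CD_r^{3/5}$.

Put $S_r=\mathbb E\|m_r(\cdot+\delta)-m_r\|_{a_r}^2$. Convexity and Eq. (A3) with common noise give $S_r\le S_{r-1}+Ca_r$. For any $k\le r$, Plancherel's identity and Eq. (A4) then yield

$$S_r\le S_k+Ca_k\le C\big(\delta^2D_k^{3/5}+D_k^{-2/3}\big).$$

For $1\le\xi\le D_r^{3/5}$, choose $\delta=1/\xi$ and $D_k\asymp\xi^{8/5}$. Then

$$\int_\xi^{2\xi}|\phi_r|^2\le C\xi S_r\le C\xi^{-1/25}.$$

For larger $\xi$, the same final bound follows from the Gaussian decay.

Duhamel's formula gives $|\phi_r-\phi_{r-1}|\le C\xi\sqrt{t_r}$. So $\phi_r$ converges to a function $\phi$ with $|\phi_r-\phi|\le C\xi\sqrt{t_r}$, and this limit defines $\varrho$. For $|v|\le\sqrt{t_r}$ and $\mathrm{Im}\,v\ge2a_r$ we obtain

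$$\mathbb E\int|m_r(E+v)-\mathfrak m(E)|^2dE\le C\big(t_r^{1/100}+a_r/\mathrm{Im}\,v\big). \tag{A5}$$

The first term bounds the bias and comes from splitting the Plancherel integral at $\xi=t_r^{-1/4}$. The second comes from Eq. (A4), since the integrated variance decreases with $y$.

### 3. Induction on scales

Let $B(\ell,y_*)=\{z:|z-E_0|\le\ell,\ y\ge y_*\}$. For small $\nu>0$, put $\ell_r=D_r^{-\zeta+\nu}$ and $y_r=D_r^{-\zeta-\nu}$. The sub-mean-value inequality and Eq. (A5) give

$$\int dE_0\;\mathbb E\sup_{B(\ell_r,y_r)}|m_r-\mathfrak m(E_0)|^2\le CD_r^{4\nu}\big(t_r^{1/100}+a_r/y_r\big)\le CD_r^{-3\nu}.$$

By the Borel–Cantelli lemma, for almost every $E_0$ the expected supremum of $|m_r-\mathfrak m|$ is at most $D_r^{-\nu}$ for all large $r$. Fix such an $E_0$ with $\varrho(E_0)>0$.

We use two results of [8], its Theorem 2.2 and Lemma 3.2. The first is extended to all $z$ and $\tau$ by a union bound over a grid. W.o.p., for bounded $z$ with $y\ge D_r^{-1+\kappa}$:

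(i) $|m_{r,\tau}(z)|\le C\log D_r$.

(ii) Along a characteristic $\dot z=-m_{r,\tau}(z)$ that stays in this region, $m_{r,\tau}(z)$ varies by at most $CD_r^{-\kappa/2}$.

Suppose that $\mathbb E\sup_{B(\ell,y_r)}|m_r-\mathfrak m|\le e\le\varrho$ for some $\ell\le1$. Let $(1+\nu/8)r\le r'\le(1+\nu/2)r$ and $\lambda_r=D_r^{-\zeta+\nu/2}$. Note that $y_r\le t_{r'}D_{r'}^{-c}$.

Take $z\in B(\ell-\lambda_r,y_r)$ and follow its characteristic backward to the start of level $r'$. There $m$ is the mean over two blocks. Continue in each block, down to level $r$. Heights only increase, and by (i) the total displacement is at most $\lambda_r$. By (ii), $m_{r',\tau}(z)$ equals, up to $D_r^{-c}$, the mean of $2^{r'-r}$ independent copies of $m_r$ evaluated at points of $B(\ell,y_r)$. We apply Hoeffding's inequality to the suprema over this set, truncated using (i). W.o.p.,

$$|m_{r',\tau}-\mathfrak m|\le e+D_r^{-c}\quad\text{on }B(\ell-\lambda_r,y_r). \tag{A6}$$

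Now let $\tau\ge t_{r'}/2$ and $z\in B(\ell-3\lambda_r,D_{r'}^{-1+\kappa})$. Let $z_0$ be the starting point of its characteristic at the beginning of level $r'$. If $\mathrm{Im}\,z_0\ge y_r$, then Eq. (A6) and (ii) give $\mathrm{Im}\,m\ge2\varrho$ along the curve, so in fact $\mathrm{Im}\,z_0\ge2\varrho\tau>2y_r$. The premise holds when $y\ge y_r$, and by continuity it persists as $y$ is lowered. Thus Eq. (A6) extends to these $z$, with the additional error $CD_{r'}^{-\kappa/2}$.

With $\kappa=1-\zeta-\nu$ this reproduces the hypothesis at level $r'$, with parameters $\ell-3\lambda_r$ and $e+D_r^{-c}$. Every level beyond $2r_0$ is reached from $r_0$ by such steps. The losses sum to at most $\ell_{r_0}/2$ and $D_{r_0}^{-c}$, which proves Proposition 1. ∎

## Appendix B: Evolution of matrix elements

We follow resolvent products along characteristics, a technique taken from work on local laws, e.g. [8,11]. Run the levels from $r_1=\lfloor\zeta j/2\rfloor$ to $L$ consecutively. Let $s$ be the remaining time and $d_s$ the current block size. Level $j$ starts at $s=T=\Gamma/(2\pi\varrho)$. We evaluate resolvents at $z_s=z+s\mathfrak m$, of height $y_s=y+\pi\varrho s$. This replaces $m$ by $m-\mathfrak m$ in Eq. (A1).

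Proposition 1 with $r_0=\lfloor r_1/2\rfloor$ and Cauchy's estimate give, w.o.p. in every block,

$$y_s^i\,|\partial^i(m-\mathfrak m)(z_s)|\le C_i\epsilon,\qquad\frac1{d_sy_s}\le\epsilon,\qquad\epsilon=\mathcal D^{-c}.$$

Factors $\int ds/y_s\le C\log\mathcal D$ are absorbed by decreasing $c$, which never depends on $i$ or on the order of a moment. Exceptional events are negligible, since all quantities are bounded by powers of $\mathcal D$.

A block at time $s'$ consists, at an earlier time $s$, of $n=d_{s'}/d_s$ independent blocks. Its normalized traces are then means over these blocks. Fix $p\ge2$ and define

$$M=\sup\|F\|_p,\qquad Q_k=\sup\,\max_{i\le k}\sqrt{d_s}\,y_s^i\,\|\partial^iq\|_{2p},$$

with suprema over $s\le T$ and the allowed energies.

### 1. The smooth part

The drift of $q$ is $(m-\mathfrak m)q'+q''/2d$. It is centered, because flipping spin $j$ preserves the law of the block and of $m$ and changes the sign of $q$. By the Marcinkiewicz–Zygmund inequality, its mean over $n$ blocks gains a factor $Cn^{-1/2}$ in $L^{2p}$. This factor is matched by the weight $\sqrt{d_s}$ in $Q_k$.

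In one block, the quadratic variation of $\partial^iq$ has rate at most $CF/(d^2y_s^{2i+2})$, with $F$ taken at $E'=E$. The Burkholder–Davis–Gundy inequality gives

$$Q_k\le C\big(Q_k^T+\sqrt{\epsilon M}+\epsilon Q_{k+2}+1\big), \tag{B1}$$

where $Q_k^T$ is the value at $s=T$. Trivially $Q_k\le C_k\mathcal D^2$, so finitely many iterations remove the term $\epsilon Q_{k+2}$.

At $s=T$ we have $q=u/2$, where $u=m-\tilde m$ compares the two independent halves of a block. For $s>T$ the same argument applies to $u$. Its drift $((b-\mathfrak m)u)'+u''/2d$ is centered by exchange symmetry. In its quadratic variation, $F$ is replaced by $C/y_s\le C/\Gamma$. Its weighted initial size is at most $C\sqrt{D_{r_1}}\le C\Gamma^{-1/4}$. Hence $(Q_k^T)^2\le C\epsilon/\Gamma$, and

$$Q_1^2\le C\epsilon\,(M+1/\Gamma). \tag{B2}$$

Let $G_a$ and $G_b$ be resolvents at the two spectral parameters or their conjugates. By the resolvent identity, $\langle G_aG_b\hat O\rangle$ is a divided difference of $q$. Therefore

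$$\|\langle G_aG_b\hat O\rangle\|_{2p}\le Q_1/(\sqrt{d_s}\,y_s). \tag{B3}$$

### 2. The line shape

We use $|G_i|^2=P_i/y_s$. The Itô differential of $F$ has three kinds of terms.

The drift of a single $P_i$ is a function of $H$ bounded by $C\epsilon P_i/y_s$. It contributes at most $C\epsilon F/y_s$.

Contractions between $P_1$ and $P_2$ give terms $\langle G_aG_b\hat O\rangle^2$, controlled by Eq. (B3), and terms $d^{-1}\langle(G_aG_b\hat O)^2\rangle$, bounded by $F/(dy_s^2)$.

The martingale has quadratic variation at rate at most

$$Cd^{-3}y_s^{-2}\,\mathrm{Tr}\big[(P_1^{1/2}\hat OP_2\hat OP_1^{1/2})^2\big]\le CF^2/(dy_s^2).$$

Integrating gives

$$\|F-F_T\|_p\le C(\sqrt\epsilon\,M+\epsilon Q_1^2). \tag{B4}$$

At $s=T$ the observable commutes with the Hamiltonian and $\hat O^2=1$. With $z_1,z_2$ the spectral parameters at that time,

$$F_T=\frac12\,\mathrm{Re}\left[\frac{m(z_1)-\overline{m(z_2)}}{z_1-\bar z_2}-\frac{m(z_1)-m(z_2)}{z_1-z_2}\right]=\frac{\pi\varrho\,\Gamma}{\Gamma^2+\omega^2}+O(\epsilon/\Gamma),$$

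because $z_1-\bar z_2=-\omega+i(\Gamma+2y)$. Equations (B2) and (B4) now give $M\le C/\Gamma$ and $Q_1^2\le C\epsilon/\Gamma$. Since $p$ is arbitrary, Markov's inequality and a union bound over a grid prove the claims on $F$ and $q$.

### 3. The fourth moment

Let $P=P_1+P_2$ and $X=P^{1/2}\hat OP^{1/2}$, so that $\Phi=\langle X^4\rangle$ and $\|\langle X^2\rangle\|_p\le C/\Gamma$. Each resolvent equals $(P/y_s)^{1/2}$ times a contraction that commutes with $P$. Hölder's inequality for traces bounds the drift of $\Phi$ by a constant times

$$\frac{\epsilon\Phi}{y_s}+\frac{\max_{a,b}|\langle G_aG_b\hat O\rangle|\,\langle X^2\rangle^{1/2}\Phi^{1/2}}{y_s}+\frac{\langle X^2\rangle^2}{y_s^2}+\frac{\Phi}{dy_s^2}.$$

The four terms come from single factors $P$, contractions of adjacent factors, contractions of opposite factors, and the transposed parts of both. By Eq. (B3) and Young's inequality,

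$$\frac{d}{d\tau}\mathbb E\Phi\le\frac{C\epsilon}{y_s}\,\mathbb E\Phi+\frac C{y_s^2\Gamma^2}.$$

Initially $\mathbb E\Phi=\mathbb E\langle P^4\rangle\le C\Gamma^{-3}$. Gronwall's inequality gives $\mathbb E\Phi\le C/(y\Gamma^2)$.

### 4. Eigenvector components

Finally, let $g=\mathrm{Im}\,G_{aa}(z_s)$, and start instead from level $r_1=\lfloor\delta L\rfloor$ with small $\delta>0$. The drift of $g$ is at most $C\epsilon g/y_s$, and its quadratic variation has rate at most $2g^2/(dy_s^2)$. Hence $\|g\|_p$ grows by at most a constant factor from its initial value, which is at most $C/t_{r_1}\le C\mathcal D^\delta$. Taking $\delta<\kappa$ and applying Markov's inequality as before completes Proposition 2. ∎

## References

[1] J. M. Deutsch, Phys. Rev. A **43**, 2046 (1991); M. Srednicki, J. Phys. A **32**, 1163 (1999).

[2] M. Kliczkowski, R. Świętek, M. Hopjan and L. Vidmar, *Fading ergodicity*, arXiv:2407.16773.

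[3] W. De Roeck and F. Huveneers, Phys. Rev. B **95**, 155129 (2017); J. Šuntajs and L. Vidmar, Phys. Rev. Lett. **129**, 060602 (2022).

[4] R. Świętek, M. Kliczkowski, M. Hopjan and L. Vidmar, arXiv:2603.23616.

[5] Y. V. Fyodorov, A. Ossipov and A. Rodriguez, J. Stat. Mech. L12001 (2009); J. Šuntajs, M. Hopjan, W. De Roeck and L. Vidmar, Phys. Rev. Research **6**, 023030 (2024).

[6] W. De Roeck and A. Hannani, arXiv:2506.13511.

[7] P. von Soosten and S. Warzel, Electron. J. Probab. **23**, 70 (2018).

[8] P. von Soosten and S. Warzel, Ann. Henri Poincaré **20**, 2877 (2019), arXiv:1811.10517.

[9] J. Fan, F. Yang and J. Yin, arXiv:2604.12248.

[10] L. Benigni, arXiv:1711.07103; Y. V. Fyodorov, M. Shcherbina and T. Shcherbina, arXiv:2611.12858.

[11] G. Cipolloni, L. Erdős and J. Henheik, arXiv:2607.02446.

[12] J. Henheik and A. Knowles, arXiv:2612.50453.

[13] G. Cipolloni, L. Erdős, J. Henheik and O. Kolupaiev, arXiv:2301.05181.

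[14] V. E. Zakharov and A. B. Shabat, Sov. Phys. JETP **34**, 62 (1972).

[15] B. Landon, P. Sosoe and H.-T. Yau, Adv. Math. **346**, 1137 (2019), arXiv:1609.09011.

[16] L. Foini and J. Kurchan, Phys. Rev. E **99**, 042139 (2019).

[17] S. Serfaty, Duke Math. J. **169**, 2887 (2020).
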